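\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbf R}}
\def\N{{\mathbf N}}
\def\Z{{\mathbf Z}}
\def\Sch{{\mathcal S}}
\def\O{\mathcal O}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\L{\mathcal L}
\def\E{\mathcal E}
\def\U{\mathcal U}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{{\sigma}}
\def\la{\lambda}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\Ai}{Ai}

\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for defocusing NLS]{On finite time blow-up for defocusing nonlinear Schr\"odinger equations in dimension three and higher}
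\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every space dimension $d\ge 3$, the defocusing nonlinear Schr\"odinger equation with a sufficiently large odd power has solutions with Schwartz initial data which blow up in finite time. The examples previously known to us require $d\ge 5$. Our solutions are WKB states whose effective Planck constant goes to zero at the blow-up time. They follow the self-similar collapse of an empty cavity in a compressible fluid, with a Painlev\'e layer at the edge of the vacuum. The construction and the stability estimate are both carried out in a phase/amplitude representation. The same result holds on the torus.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper deals with the defocusing equation
\begin{equation}\label{eq:nls}
 i\d_t u+\frac12\Delta u=|u|^{2\si}u,\qquad x\in\R^d,
\end{equation}
where $u$ is complex-valued, $d\ge3$, and $\si$ is a positive integer. The nonlinearity is thus a polynomial of odd degree $p=2\si+1$. An initial datum in the Schwartz class $\Sch(\R^d)$ generates a unique local smooth solution, which can be continued as long as it stays bounded. The mass and the energy
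\[
 \int_{\R^d}\Big(\frac12|\nabla u|^2+\frac{|u|^{2\si+2}}{\si+1}\Big)dx
\]
are conserved. If $\si\le 2/(d-2)$, smooth solutions are global; see \cite{CKSTT} for the critical case $d=3$, $\si=2$. We are interested in the \emph{energy-supercritical} range $\si>2/(d-2)$.

\subsection{The question of global regularity}

Whether smooth solutions are global in the supercritical range is a classical question, raised for instance by Bourgain \cite{Bo00}. Tao \cite{Ta18} obtained blow-up for suitably designed defocusing \emph{systems}. For the scalar equation, the first singular solutions are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, for
\[
 (d,p)\in\{(5,9),(6,5),(8,3),(9,3)\}.
\]
Non-radial and periodic solutions of the same type were constructed in \cite{CGSS}. The recent preprint \cite{OAI} gives a stable self-similar blow-up on the twelve-dimensional torus, for a large odd power. As far as we know, the question has remained open for every supercritical power in dimensions three and four.

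The restriction on the dimension in \cite{MRRS} comes from the mechanism used there. To explain it, and the way around it, we pass to hydrodynamic variables.

\subsection{WKB analysis}\label{sec:wkb}

Since \eqref{eq:nls} is reversible, we place the singularity at $(t,x)=(0,0)$ and work with $t>0$. For real-valued $A$ and $\phi$, the function $u=Ae^{i\phi}$ satisfies
\begin{equation}\label{eq:madelung}
 i\d_t u+\frac12\Delta u-|u|^{2\si}u=e^{i\phi}\left(i\D A-LA\right),
\end{equation}
where
\begin{equation}\label{eq:DL}
\begin{aligned}
 &D=\d_t+\nabla\phi\cdot\nabla, &&\D=D+\frac12\Delta\phi,\\
 &V=\d_t\phi+\frac12|\nabla\phi|^2+A^{2\si},\qquad &&L=-\frac12\Delta+V.
\end{aligned}
\end{equation}
Set $\alpha=1/\si$ and $r=|x|$. If the term $\Delta A$ is dropped, then in the radial case $v=\d_r\phi$ and $h=A^{2\si}$ solve the compressible Euler equations
\begin{equation}\label{eq:euler}
 \d_tv+v\d_rv+\d_rh=0,\qquad
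 \alpha(\d_th+v\d_rh)+h\Big(\d_rv+\frac{d-1}{r}v\Big)=0.
\end{equation}
We look for self-similar solutions with length scale $R=t^{1/\la}$:
\begin{equation}\label{eq:selfsim}
 v=\frac{r}{\la t}\,w(\xi),\qquad h=\alpha\Big(\frac{r}{\la t}\Big)^2S(\xi),\qquad \xi=\log\frac rR.
\end{equation}
Then \eqref{eq:euler} becomes
\begin{equation}\label{eq:ode}
\left\{
\begin{aligned}
 (w-1)w'+\alpha S'&=w(\la-w)-2\alpha S,\\
 Sw'+\alpha(w-1)S'&=S\big(2\alpha\la-(d+2\alpha)w\big).
\end{aligned}
\right.
\end{equation}
This system is singular at the zeros of the \emph{sonic function}
\[
 \Gamma=S-(1-w)^2 .
\]

In the units of time, length and amplitude dictated by \eqref{eq:selfsim} at time $t$, \eqref{eq:nls} is a semi-classical equation with Planck constant
\[
 \eps=t/R^2=t^{1-2/\la}.
\]
The Euler approximation is therefore relevant as $t\to0$ when $\la>2$. The solutions of \cite{MRRS} are built on the smooth implosions of \cite{MRRS2}, whose density is positive at the center. The exponents used there lie below $(d+2\alpha)/(\sqrt d+2\alpha)<\sqrt d$, and this forces $d\ge5$.

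We use instead flows in which the ball $\{r<R\}$ is \emph{empty}. For an incompressible fluid, Rayleigh's computation \cite{Ra17} shows that such a cavity collapses with $\la=(d+2)/2$, which exceeds $2$ as soon as $d\ge3$. A large value of $\si$ corresponds to a nearly incompressible fluid. The profiles we need are the following.

\begin{hyp}\label{hyp:profile}
For some $\la>2$, the system \eqref{eq:ode} has a smooth solution $(w,S)$ on a neighborhood of $[0,\infty)$ such that:
\begin{itemize}
\item $(w,S)(0)=(1,0)$, $S>0$ on $(0,\infty)$, and $(w,S)\to(0,0)$ as $\xi\to+\infty$.
\item On $[0,\infty)$, the function $\Gamma$ has exactly two zeros, $0$ and $\xi_*>0$. Both are simple, and $w(\xi_*)<1$.
\end{itemize}
\end{hyp}

\begin{proposition}\label{prop:profile}
Let $d\ge3$. Assumption~\ref{hyp:profile} is satisfied for all sufficiently large $\si$, with an exponent $\la$ which tends to $(d+2)/2$ as $\si\to\infty$.
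\end{proposition}

Self-similar collapsing cavities are classical in gas dynamics. They were found numerically by Hunter \cite{Hu60}, and studied further in \cite{BK63,La81}. We do not claim their discovery, but we give a proof of Proposition~\ref{prop:profile} which involves no numerical computation.

\subsection{Main results}

\begin{theorem}\label{theo:main}
Let $d\ge3$. There exists $\si_0(d)$ such that for every integer $\si\ge\si_0(d)$, we can find $\la>2$, $T>0$ and a radial solution $u\in C^\infty([0,T);\Sch(\R^d))$ to \eqref{eq:nls} with the following properties.

\noindent $1.$ The solution blows up at time $T$: for some $C>0$,
\[
 C^{-1}\le (T-t)^{2-2/\la}\|u(t)\|_{L^\infty}^{2\si}\le C,\qquad 0\le t<T.
\]
$2.$ Let $h$ be given by \eqref{eq:selfsim} for $r\ge R$, and by $0$ for $r\le R$. Locally uniformly in $y\in\R^d$,
\[
 (T-t)^{2-2/\la}\big|u\big(t,(T-t)^{1/\la}y\big)\big|^{2\si}\longrightarrow h(1,|y|)\quad\text{as }t\to T.
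\]
$3.$ As $t\to T$, $u(t)$ converges in $C^\infty(\R^d\setminus\{0\})$ to a function $u^*$, and $|x|^{2\la-2}|u^*(x)|^{2\si}$ has a positive limit as $x\to0$.

\noindent More generally, the conclusion holds for every positive integer $\si$ for which Assumption~\ref{hyp:profile} is satisfied.
\end{theorem}

Since $\la>2$, the blow-up is faster than the rate $\|u(t)\|_{L^\infty}^{2\si}\approx(T-t)^{-1}$ given by the scaling of \eqref{eq:nls}. The construction is local in space, so we also obtain:

\begin{corollary}\label{cor:torus}
For the same $d$ and $\si$, the equation \eqref{eq:nls} posed on $\R^d/(2\pi\Z)^d$ has a solution with $C^\infty$ initial datum whose $L^\infty$-norm blows up in finite time.
\end{corollary}

\begin{remark}
We do not compute $\si_0(d)$, and we prove nothing about small supercritical powers, such as $p=7$ in dimension three. We make no claim on the stability of this blow-up under perturbations of the initial datum.
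\end{remark}

\subsection{Scheme of the proof}

We construct an approximate solution with an error $\O(t^\infty)$, and we correct it by solving the equation from the singular time. Arguing from the singular time goes back to Merle \cite{Me90}. It was combined with hydrodynamic expansions of high order by Shao, Wei and Zhang \cite{SWZ}, for the wave equation and without vacuum.

A direct Gronwall argument on the wave function costs a factor
\[
 \exp\Big(C\int_t^{t_0}\|u(\tau)\|_{L^\infty}^{2\si}d\tau\Big)\approx e^{C/\eps},
\]
which no expansion in powers of $\eps$ can absorb. Carles \cite{Ca13} met the same obstacle in the analysis of splitting schemes. Building on the work of Grenier \cite{Gr98}, he removed it by measuring both consistency and stability on a phase/amplitude pair, in which the phase is allowed to depend on $\eps$ and the amplitude to be complex. This is the idea we borrow. In such variables, each dyadic time interval costs a fixed constant, so the total loss is only a power of $t$.

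The new difficulty is the vacuum. The limiting amplitude behaves like $(r-R)_+^{\alpha/2}$, whereas the estimates of \cite{Ca13,Gr98} require amplitudes which are smooth uniformly in $\eps$. As for trapped condensates at rest \cite{DPS,GP11}, the edge is regularized by a Painlev\'e layer. Here the layer moves and is coupled to the flow. We use the freedom in the choice of the phase twice. In the layer, the phase receives $\eps$-dependent corrections, so that the amplitude is transported to infinite order. Inside the cavity, where the equation puts no constraint on the phase, we choose it so that $V$ is a positive barrier.

Proposition~\ref{prop:profile} is proved in Section~\ref{sec:profile}. Section~\ref{sec:background} treats the model problems in the layer and in the fluid, and Section~\ref{sec:approx} matches them. The stability estimate is established in Section~\ref{sec:flow}, and we conclude in Section~\ref{sec:end}.

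\smallbreak
\noindent{\bf Notations.} From Section~\ref{sec:background} on, $d$, $\si$ and the profile are fixed, and constants may depend on them. We fix a smooth function $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $t_0>0$ small, we use two spaces of smooth functions on $(0,t_0]\times\R^d$:
\begin{itemize}
\item $f\in\T$ (tempered) if $f$ and each of its derivatives is $\O(1+(t+r)^{-C})$, for some $C$ depending on the derivative.
\item $f\in\F$ (flat) if $f$ and all its derivatives are $\O(\min(1,t+r)^n)$ for every $n$.
\end{itemize}
The space $\T$ is an algebra, and $\F$ is an ideal of $\T$. The elements of $\F$ extend smoothly to $t=0$.

\section{Collapsing cavities for the Euler equations}\label{sec:profile}

In this section we prove Proposition~\ref{prop:profile}. Fix
\[
 \max(2,\sqrt d)<\la_1<\frac{d+2}2<\la_2<d .
\]
It suffices to find an admissible $\la\in(\la_1,\la_2)$ for all small $\alpha$. Every smallness condition on $\alpha$ below is uniform in $\la\in[\la_1,\la_2]$.

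\subsection{The phase plane}

Solving \eqref{eq:ode} for the derivatives gives $\Gamma w'=F$ and $\Gamma S'=SG/\alpha$, where
\begin{align*}
 F&=w(1-w)(\la-w)-\big(dw-2\alpha(\la-1)\big)S,\\
 G&=w\big((d-1)w-(d-\la)\big)+2\alpha\big((1-w)(\la-w)-S\big).
\end{align*}
These functions are related by
\begin{equation}\label{eq:FG}
 F-(1-w)G=\Gamma\big(2\alpha\la-(d+2\alpha)w\big).
\end{equation}
We study the polynomial vector field $(\dot w,\dot S)=(F,SG/\alpha)$, and recover $\xi$ from $\dot\xi=\Gamma$.

On the curve $\Gamma=0$ we have $G=(d-1)w^2-(d-\la)w+2\alpha(\la-1)(1-w)$. The roots of this polynomial are
\[
 w_-=2\alpha\frac{\la-1}{d-\la}+\O(\alpha^2),\qquad w_+=\frac{d-\la}{d-1}+\O(\alpha).
\]
By \eqref{eq:FG}, $P_*=(w_-,(1-w_-)^2)$ is an equilibrium. Since $\la^2>d$, for small $\alpha$ we have
\begin{equation}\label{eq:signs}
 2\alpha\la-(d+2\alpha)w<0\quad\text{and}\quad \d_SF<0\qquad\text{for }w\ge w_-.
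\end{equation}
Let
\[
 \Omega=\{w_-<w<1,\ \Gamma>0,\ F<0\}.
\]

The point $(1,0)$ is a saddle, with eigenvalues $-(\la-1)$ and $(\la-1)/\alpha$. Its unstable manifold is an analytic curve
\[
 w=1-\frac{\alpha\,(d-2\alpha(\la-1))}{(1+\alpha)(\la-1)}\,S+\O(S^2).
\]
Along it, $d\xi/dS=\alpha\Gamma/(SG)$ is analytic and positive at $S=0$. We obtain an analytic solution of \eqref{eq:ode} near $\xi=0$, with $(w,S)(0)=(1,0)$ and $\Gamma'(0)=S'(0)>0$. Its part $S>0$ starts in $\Omega$. We call this orbit $\gamma_\la$.

At a point where $F=0$, $\Gamma>0$ and $w_-\le w<1$, \eqref{eq:FG} and \eqref{eq:signs} give $G>0$, hence $\dot F<0$. So $\gamma_\la$ cannot leave $\Omega$ at such a point. Set $\Pi=\alpha S$. In $\Omega$ we have $0<-F\le dS$, and therefore
\begin{equation}\label{eq:slope}
 \frac{d\Pi}{dw}=\frac{SG}F,\qquad \Big|\frac{d\Pi}{dw}\Big|\ge\frac{|G|}d .
\end{equation}

\subsection{The incompressible limit}

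In a fixed neighborhood of $(w,\Pi)=(1,0)$ we have $G\ge1/2$. Hence \eqref{eq:slope} yields $1-w\le2d\,\Pi$ on the initial part of $\gamma_\la$. As long as $\Pi$ and $(1-w)/\Pi$ are bounded, we have $\Gamma/S=1+\O(\alpha)$, and
\[
 w'=-dw+\O(\alpha),\qquad \Pi'=w\big((d-1)w-(d-\la)\big)-2\Pi+\O(\alpha).
\]
With $y=e^\xi$, the solution of the limiting system is
\[
 w^0=y^{-d},\qquad y^2\Pi^0=\frac{1-y^{2-2d}}2-\frac{d-\la}{d-2}\big(1-y^{2-d}\big).
\]
By Gronwall's lemma, $(w,\Pi)\to(w^0,\Pi^0)$ as $\alpha\to0$, uniformly on any interval $[0,\xi_1]$ such that $\Pi^0>0$ on $(0,\xi_1]$. The corresponding part of $\gamma_\la$ lies in $\Omega$. The function $y^2\Pi^0$ increases while $w^0>(d-\la)/(d-1)$. Thus $\gamma_\la$ enters $\{w<w_+\}$ before it leaves $\Omega$.

In $\Omega$, $w$ decreases along $\gamma_\la$, and $S$ stays bounded because $G<0$ for large $S$. Exactly one of the following cases occurs.
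\begin{enumerate}
\item[(I)] The orbit leaves $\Omega$ through the half-line $\{w=w_-,\ \Gamma>0\}$.
\item[(II)] The orbit leaves $\Omega$ through the arc $\{\Gamma=0,\ w_-<w<w_+\}$.
\item[(III)] The orbit stays in $\Omega$.
\end{enumerate}
The exit is transversal in the first two cases: $F<0$ in case (I), and $\dot\Gamma=(2+1/\alpha)SG<0$ in case (II). Hence each of these cases is an open condition on $\la$. In case (III), the $\omega$-limit set is an invariant subset of a vertical line, on which $F$ has at most one zero. It is therefore an equilibrium, and \eqref{eq:FG} shows that this equilibrium is $P_*$.

Let $\la=\la_1$. As $y\to\infty$, $y^2\Pi^0$ tends to $(2\la-d-2)/(2d-4)$, which is negative. So $\Pi^0$ vanishes again, at a point where $w^0=w_1\in(0,\frac{d-\la}{d-1})$. Fix $w_2\in(w_1,\frac{d-\la}{d-1})$. For small $\alpha$, we have $G\le-c<0$ in the strip $w_1/2\le w\le w_2$. By the above convergence, $\gamma_\la$ reaches a point where $w_1<w<w_2$ and $\Pi<cw_1/(2d)$. In view of \eqref{eq:slope}, it must leave $\Omega$ before $w$ decreases to $w_1/2$. This is case (II).

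Let $\la=\la_2$. The first equation in \eqref{eq:ode} gives
\[
 \frac{d}{d\xi}\Big[y^2\Big(\Pi+\frac{w^2}2-w\Big)\Big]=(\la-2)y^2w>0\quad\text{in }\Omega .
\]
For the limiting solution, the bracket tends to $(2\la-d-2)/(2d-4)>0$, and $\Pi^0>0$ for all $y>1$. For small $\alpha$, the bracket thus becomes positive along $\gamma_\la$, and remains so. From then on,
\[
 S\ge\frac{w_--w_-^2/2}\alpha=\frac{2(\la-1)}{d-\la}+\O(\alpha)>1 ,
\]
which rules out (II) and (III). This is case (I).

By connectedness, case (III) occurs for some $\la\in(\la_1,\la_2)$.

\subsection{Crossing the sonic point}

Set $w=2\alpha\omega$. In the variables $(\omega,S)$, the vector field depends smoothly on $\alpha$ up to $\alpha=0$, where it reads
\[
 \dot\omega=\la\omega-(d\omega-\la+1)S,\qquad \dot S=2S\big(\la-S-(d-\la)\omega\big),\qquad \Gamma=S-1 .
\]
The point $P_*$ becomes $(\omega_*,1)$, with $\omega_*=(\la-1)/(d-\la)$. The Jacobian matrix at this point is
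\[
 -\begin{pmatrix} d-\la&\la\omega_*\\ 2(d-\la)&2\end{pmatrix},
\]
and its determinant is $2(d-\la^2)<0$. So $P_*$ is a saddle. By the Perron--Frobenius theorem, its stable direction is spanned by a vector with positive entries, which is transversal to $\{\Gamma=0\}$.

These properties persist for small $\alpha$. In case (III), $\gamma_\la$ is then one branch of the stable manifold of $P_*$. On this analytic curve, $\Gamma$ and $\dot S$ both have simple zeros at $P_*$, so $d\xi/dS=\Gamma/\dot S$ is analytic and nonzero. The solution therefore reaches $P_*$ at a finite $\xi_*$, where $\Gamma$ has a simple zero, and continues analytically along the other branch.

For $\alpha=0$, this other branch starts in $\{\omega<\omega_*,\ 0<S<1\}$. In that region,
\[
 S'\le-2S,\qquad \omega'=-\frac{(\la-dS)\omega+(\la-1)S}{1-S},
\]
and $\omega'=-\la\omega_*<0$ on $\omega=\omega_*$. The branch thus stays in the region, and $S\to0$. Then $\omega\to0$, since the equation for $\omega$ is linear, with a coefficient tending to $-\la$. The origin is a hyperbolic sink for the flow in $\xi$. By continuous dependence, for small $\alpha$ the branch still converges to the origin within $\{\Gamma<0,\ S>0\}$. This proves Proposition~\ref{prop:profile}.

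\section{Technical background}\label{sec:background}

From now on, $\si$ is a positive integer and Assumption~\ref{hyp:profile} holds.

\subsection{Rewriting the equation in the WKB regime}

We use the coordinates $(r,z)$ instead of $(t,r)$, with
\[
 s=\frac t{r^\la}=e^{-\la\xi},\qquad z=1-s,\qquad \delta=r^\nu,\quad \nu=\frac{2(\la-2)}3,\qquad Z=\frac z\delta .
\]
The fluid occupies $0<z\le1$, and $z=1$ corresponds to $t=0$. The layer is the region $|z|\lesssim\delta$. Denoting by $\theta$ the operator $r\d_r$ at fixed $z$, we have
\[
 \d_t=-r^{-\la}\d_z,\qquad r\d_r\big|_{t}=X:=\theta+\la s\d_z .
\]
Write $\phi=r^{2-\la}\Phi$ and $A=e^a$, and set
\begin{gather*}
 \tilde X=X+2-\la,\qquad W=\tilde X\Phi=r^{\la-1}\d_r\phi,\qquad H=r^{2\la-2}A^{2\si},\\
 M=r^\la D=W\theta+(\la sW-1)\d_z,\qquad \tilde M=M+(2-\la)W.
\end{gather*}
Then $LA=r^{2-2\la}E_1A$ and $2\D A=r^{-\la}E_2A$, where
\begin{equation}\label{eq:E}
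\begin{aligned}
 E_1&=-\d_z\Phi+\frac12W^2+H-\frac{\delta^3}2\big(X^2a+(Xa)^2+(d-2)Xa\big),\\
 E_2&=2Ma+(X+d-\la)W .
\end{aligned}
\end{equation}
If $(\Phi,a)$ is replaced by $(\Phi+\psi,a+m)$, these errors become $E_1+I_1$ and $E_2+I_2$, with
\begin{equation}\label{eq:incr}
\begin{aligned}
 I_1&=\tilde M\psi+\frac12(\tilde X\psi)^2+H\big(e^{2\si m}-1\big)\\
 &\quad-\frac{\delta^3}2\big(X^2m+(2Xa+d-2)Xm+(Xm)^2\big),\\
 I_2&=2Mm+(X+2Xa+d-\la)\tilde X\psi+2(\tilde X\psi)(Xm).
\end{aligned}
\end{equation}

In these coordinates, the flow \eqref{eq:selfsim} is $v=r^{1-\la}W_0(z)$, $h=r^{2-2\la}H_0(z)$, with
\[
 W_0=\frac w{\la s},\qquad H_0=\frac{\alpha S}{(\la s)^2}.
\]
Both functions are smooth up to $z=1$. Indeed, near the origin, $(w,\sqrt S)$ solves a smooth autonomous system with linear part $-\la\,\mathrm{Id}$. Hence $(w,\sqrt S)/s$ is bounded, and it solves a system in the variable $s$ which is regular at $s=0$. Moreover, the logarithmic derivative of $\sqrt S/s$ with respect to $\xi$ is integrable at infinity. Thus $W_0,H_0\in C^\infty([-z_0,1])$ for some $z_0>0$, and
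\[
 H_0>0\text{ on }(0,1],\qquad H_0(0)=0,\qquad \kappa:=H_0'(0)>0,\qquad \la W_0(0)=1.
\]
The closed form $v\,dr-(v^2/2+h)\,dt$ is homogeneous of degree $2-\la\ne0$, so it has the primitive
\[
 \frac{rv-\la t(v^2/2+h)}{2-\la}=r^{2-\la}\Phi_0(z).
\]
In particular, $W_0=\tilde X\Phi_0$ and $-\Phi_0'+\frac12W_0^2+H_0=0$. For $z>0$ we set $a_0=\frac\alpha2\log h$. We denote by $M_0$, $\tilde M_0$ the operators associated with $W_0$.

\subsection{The model problem in the layer}

Let $e\in\alpha\Z$. An \emph{inner profile of order $e$} is a smooth function of $Z\in\R$ with two properties:
\begin{itemize}
\item As $Z\to-\infty$, it grows at most polynomially, and so does each of its derivatives.
\item As $Z\to+\infty$, it has an asymptotic expansion in the functions $Z^{e-n\alpha}(\log Z)^l$, $n,l\in\N$.
\end{itemize}
Here and below, expansions contain finitely many values of $l$ for each $n$, and may be differentiated term by term. Profiles are also allowed to depend polynomially on the parameter $\log r$. Note that $1\in\alpha\N$.

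We will use the following consequence of the maximum principle. Suppose that $f$ is polynomially bounded and $f''=qf+\O(Z^{-\infty})$ near $+\infty$, with $q\to+\infty$. Then
\begin{equation}\label{eq:decay}
 f=\O(Z^{-\infty}).
\end{equation}
To see this, compare $\pm f$ with $CZ^{-n}+\eta e^Z$, and let $\eta\to0$.

\begin{lemma}\label{lem:Y}
The equation
\begin{equation}\label{eq:painleve}
 \frac{\la^2}2Y''=(Y^{2\si}-\kappa Z)Y
\end{equation}
has a positive solution on $\R$ such that, for some $c,c'>0$,
\begin{align*}
 Y&\sim(\kappa Z)^{\alpha/2}\Big(1+\sum_{n\ge1}y_nZ^{-3n}\Big)&&\text{as }Z\to+\infty,\\
 Y&=c\Ai(-c'Z)\big(1+\O(|Z|^{-\infty})\big)&&\text{as }Z\to-\infty,
\end{align*}
and both expansions may be differentiated. The function $J=Y^{-2}\int_{-\infty}^ZY^2$ satisfies $|J^{(n)}(Z)|\lesssim\langle Z\rangle^{1-n}$ for all $n$.
\end{lemma}

\begin{proof}
Hastings and McLeod \cite{HM80} proved that for every $\mu>0$, the equation $y''=xy+2y|y|^\mu$ has a positive solution on $\R$, equivalent to $(-x/2)^{1/\mu}$ at $-\infty$ and to a multiple of $\Ai(x)$ at $+\infty$. After a reflection and a scaling, this provides $Y$, with the stated leading terms.

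At $+\infty$, the coefficients $y_n$ are determined recursively by \eqref{eq:painleve}. The difference between $Y$ and an asymptotic sum of this series satisfies \eqref{eq:decay}, and its derivatives are estimated by using the equation. At $-\infty$, set $Y_1=\Ai(-c'Z)$, where $c'=(2\kappa/\la^2)^{1/3}$. The claim follows by integrating
\[
 \big(Y_1^2(Y/Y_1)'\big)'=2\la^{-2}Y^{2\si+1}Y_1
\]
from $-\infty$. Finally, the bounds on $J$ at $+\infty$ follow from the expansion of $Y$. At $-\infty$, the Airy asymptotics and repeated integrations by parts show that $J$ is a symbol of order $-1/2$.
\end{proof}

\begin{lemma}\label{lem:inner}
Let $g_1$ and $g_2$ be inner profiles of orders $-\alpha$ and $-1-\alpha$. There exist inner profiles $N$ of order $-1-\alpha$ and $\Psi$ of order $1-\alpha$ such that
\[
 L_1N:=2\si Y^{2\si}N-\frac{\la^2}{2Y^2}(Y^2N')'=g_1,\qquad
 L_2\Psi:=\frac{\la^2}{Y^2}(Y^2\Psi')'=g_2 .
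\]
\end{lemma}

\begin{proof}
Let $\Psi$ be a primitive of $\la^{-2}Y^{-2}\int_{-\infty}^ZY^2g_2$. Since $Y'/Y\to+\infty$ at $-\infty$, $\Psi$ and its derivatives grow at most polynomially there. At $+\infty$, $Y^2g_2$ is of order $-1$, so its primitive is of order $0$, and $\Psi$ is of order $1-\alpha$.

For $n\ge1$, we have $L_1\langle Z\rangle^n\gtrsim\langle Z\rangle^{n-1/2}$ when $|Z|$ is large. This comes from the zero order term at $+\infty$, and from the first order term at $-\infty$. Since $L_11>0$, there is $C_n$ such that
\[
 L_1\big(\langle Z\rangle^n+C_n\big)\gtrsim\langle Z\rangle^{n-1/2}\quad\text{on }\R.
\]
Choose $n$ so that the right hand side dominates $|g_1|$. We solve the Dirichlet problem on larger and larger intervals. By the maximum principle, we obtain in the limit a solution $N=\O(\langle Z\rangle^n)$. Its derivatives grow at most polynomially, by interior estimates.

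Near $+\infty$, recursive division by $2\si Y^{2\si}\approx2\si\kappa Z$ gives a formal solution of order $-1-\alpha$. If $N_1$ is an asymptotic sum of it, then $f=Y(N-N_1)$ satisfies
\[
 \frac{\la^2}2f''=\big((2\si+1)Y^{2\si}-\kappa Z\big)f+\O(Z^{-\infty}).
\]
We conclude by \eqref{eq:decay}.
\end{proof}

\subsection{The model problem in the fluid}

An \emph{outer profile of order $e$} is a smooth function of $z\in(0,1]$ which has an expansion in the functions $z^{e+n\alpha}(\log z)^l$ as $z\to0$. Again, a polynomial dependence on $\log r$ is allowed.

\begin{lemma}\label{lem:outer}
Let $k>0$, and let $f_1$, $f_2$ be outer profiles of orders $0$ and $-1$. The linearized Euler system
\begin{equation}\label{eq:lineuler}
\left\{
\begin{aligned}
 &\tilde M_0\psi+2\si H_0m=\delta^kf_1,\\
 &2M_0m+(X+2Xa_0+d-\la)\tilde X\psi=\delta^kf_2
\end{aligned}
\right.
\end{equation}
has a solution of the form $\psi=\delta^k(\psi^\sharp+\psi^\flat)$, $m=\delta^km^\sharp$. Here $\psi^\sharp$ and $m^\sharp$ are outer profiles of orders $1$ and $-1$, and $\psi^\flat$ is a polynomial in $\log r$ with coefficients in $C^\infty([0,1])$.
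\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a smooth source.} We have $M_0=W_0\theta+(w-1)\d_z$, and $w-1$ vanishes at $z=0$. The first equation determines $m$, which has the required form if $\psi$ does. Multiplying the second equation by $\si H_0$, we get $P(\theta)\psi=\delta^kf$, where $f$ is an outer profile of order $0$ and
\[
 P(\theta)=\si H_0(X+2Xa_0+d-\la)\tilde X-H_0M_0H_0^{-1}\tilde M_0 .
\]
Since $2Xa_0=\alpha(\la sH_0'/H_0+2-2\la)$, we find
\[
 P(\zeta)=\Gamma\d_z^2+p_1(z,\zeta)\d_z+p_0(z,\zeta).
\]
The coefficients are smooth on $[0,1]$ and polynomial in $\zeta$. As a function of $z\in[0,1]$, $\Gamma$ has exactly two zeros, $0$ and $z_*\in(0,1)$, both simple. Moreover, $\d_z\Gamma(0)=\si\la^2\kappa$ and $p_1(0,\zeta)=\la^2\kappa$.

Up to terms which do not lower the order at $z=0$, $P(\theta)$ is thus a multiple of $z\d_z^2+\alpha\d_z$. This operator maps $z^{e+1}\R[\log z]$ onto $z^e\R[\log z]$. Solving term by term and taking an asymptotic sum, we find $\psi^\sharp$ of order $1$ which solves the equation up to a remainder vanishing to infinite order at $z=0$. It remains to solve
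\begin{equation}\label{eq:Psmooth}
 P(\theta)\psi=r^{\zeta_0}(\log r)^lf(z),\qquad f\in C^\infty([0,1]),\quad \zeta_0=k\nu .
\end{equation}

\emph{Step 2: Fredholm property.} Let $\zeta$ vary in a disc of the complex plane, and let $n$ be large, depending on the disc. We claim that
\[
 P(\zeta):\{\psi\in C^{n+1}([0,1]),\ \Gamma\psi'\in C^{n+1}([0,1])\}\longrightarrow C^n([0,1])
\]
is Fredholm of index $0$. Consider first the operator $g\mapsto\Gamma g'+p_1g$, from $\{g\in C^n,\ \Gamma g\in C^{n+1}\}$ to $C^n$, on an interval containing a single zero $\bar z$ of $\Gamma$. After multiplication on both sides by smooth nonvanishing functions, it becomes $(z-\bar z)\d_z+\beta$, with $\beta$ constant. If $n+\RE\beta>0$, it is an isomorphism between the subspaces of functions which are $\O(|z-\bar z|^n)$, with inverse
\begin{equation}\label{eq:fuchs}
 f\longmapsto\int_0^1\tau^{\beta-1}f\big(\bar z+\tau(z-\bar z)\big)d\tau .
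\end{equation}
Both subspaces have codimension $n$. The index is therefore $0$ on $[0,z_*/2]$ and on $[z_*/2,1]$. Gluing these intervals imposes $n+2$ conditions in the domain and $n+1$ in the target, so the index on $[0,1]$ is $-1$. The map $\psi\mapsto\psi'$ has index $1$, and the term $p_0\psi$ is compact. The claim follows.

\emph{Step 3: injectivity for $\zeta$ real and very negative.} Let $\psi$ be a real element of the kernel, and set $\varphi=r^{2-\la+\zeta}\psi(z)$. With $\rho=h^\alpha$, $\mathbf v=vx/r$ and $\dot\varphi=(\d_t+\mathbf v\cdot\nabla)\varphi$, the equation reads
\[
 \alpha\rho\,(\d_t+\mathbf v\cdot\nabla)(\dot\varphi/h)=\DIV(\rho\nabla\varphi).
\]
By \eqref{eq:euler}, the acoustic energy density $\mathfrak e=\frac\rho2(|\nabla\varphi|^2+\alpha\dot\varphi^2/h)$ satisfies
\[
 \big|\d_t\mathfrak e+\DIV(\mathfrak e\mathbf v-\rho\dot\varphi\nabla\varphi)\big|\lesssim|\nabla\mathbf v|\,\mathfrak e\lesssim\mathfrak e/t,
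\]
with constants independent of $\zeta$.

Let $\mathfrak E(t)$ be the integral of $\mathfrak e$ over the shell $0<z<z_*$. It is finite, because $\mathfrak e=\O(z^{\alpha-1})$. The spheres $z=\text{const}$ move with speed $r/(\la t)$, so the boundary terms in $\mathfrak E'(t)$ involve the quantity
\[
 \Big(\frac r{\la t}-v\Big)\mathfrak e-\rho\dot\varphi\,\d_r\varphi .
\]
It is $\O(z^\alpha)$ as $z\to0$. It is nonnegative at $z=z_*$, where $r/(\la t)-v=\sqrt{h/\alpha}$. We infer $t\mathfrak E'\ge-C\mathfrak E$. On the other hand, $\mathfrak E(t)=\mathfrak E(1)t^{(2\zeta+C')/\la}$ by homogeneity, with $C'$ independent of $\zeta$.

If $\zeta$ is sufficiently negative, then $\mathfrak E=0$. So $\varphi$ is constant in the shell, and homogeneous of nonzero degree, that is, $\psi=0$ on $[0,z_*]$. In particular, $\psi'=\O(|z-z_*|^n)$. Formula \eqref{eq:fuchs} and Gronwall's lemma then give $\psi=0$ on $[z_*,1]$.

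\emph{Step 4: conclusion.} Take a disc containing $\zeta_0$ and a point as in Step~3. By the analytic Fredholm theorem, $P(\zeta)^{-1}f$ is meromorphic in this disc. It takes its values in $C^{n+1}([0,1])$ for every large $n$. Integrating over a small circle around $\zeta_0$, we see that
\[
 \psi=\frac{l!}{2\pi i}\oint\frac{r^\zeta\,P(\zeta)^{-1}f}{(\zeta-\zeta_0)^{l+1}}\,d\zeta
\]
solves \eqref{eq:Psmooth}. It is the product of $r^{\zeta_0}$ and a polynomial in $\log r$ with smooth coefficients. We take its real part.
\end{proof}

\subsection{Functions of two scales}

To match inner and outer profiles, we use polyhomogeneous functions; see e.g. \cite{Gri01}. Fix a small $r_0<1$, and consider the region
\begin{equation}\label{eq:region}
 0<r\le r_0,\qquad z\le1,\qquad Z\ge-2|\log r| .
\end{equation}
For $j,k\in\alpha\Z$, let $\A^{j,k}$ be the space of smooth functions on this region with the following behavior.
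\begin{itemize}
\item On $Z\ge1$, take $z$ and $Z$ as coordinates, so that $\delta=z/Z$. There, the function is polyhomogeneous, with terms $z^{j+n\alpha}(\log z)^l$ as $z\to0$ and $Z^{-k-n\alpha}(\log Z)^l$ as $Z\to\infty$. This means that it has an expansion in each variable, whose coefficients have an expansion in the other one. After $n$ orders, the remainders are respectively $\O(z^{j+n\alpha-\eta}Z^{-k+\eta})$ and $\O(z^{j-\eta}Z^{-k-n\alpha+\eta})$ for all $\eta>0$, and they remain so under the action of $z\d_z$ and $Z\d_Z$.
\item On $Z\le2$, the function has an expansion $\sum\delta^{j+n\alpha}(\log r)^lg_{n,l}(Z)$, where the $g_{n,l}$ and their derivatives grow at most polynomially. After $n$ orders, the remainder is $\O(\delta^{j+n\alpha-\eta})$ for all $\eta>0$, and it remains so under the action of $\theta$ and $\delta\d_z$.
\end{itemize}
Up to logarithms, an element of $\A^{j,k}$ has size $\delta^j$ in the layer and $\delta^k$ in the bulk of the fluid. The following rules are direct consequences of the definition.
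\begin{enumerate}
\item[(a)] $\A^{j,k}\A^{j',k'}\subset\A^{j+j',k+k'}$. If $m\in\A^{j,k}$ with $j,k>0$, then $e^m-1-m\in\A^{2j,2k}$.
\item[(b)] $\delta\in\A^{1,1}$, $z\in\A^{1,0}$, and smooth functions of $z$ belong to $\A^{0,0}$. The operator $\theta$ preserves $\A^{j,k}$, and $\d_z$ (at fixed $r$) maps it to $\A^{j-1,k}$.
\item[(c)] An element of $\A^{j,k}$ has an \emph{inner term} $\delta^jg(Z)$ and an \emph{outer term} $\delta^kf(z)$, where $g$ and $f$ are inner and outer profiles of order $j-k$. If $g=0$, it belongs to $\A^{j+\alpha,k}$. If $f=0$, it belongs to $\A^{j,k+\alpha}$.
\item[(d)] Conversely, for such profiles, $\delta^jg(Z)$ and $\delta^k\chi(Z-3)f(z)$ belong to $\A^{j,k}$.
\end{enumerate}

\section{The approximate solution}\label{sec:approx}

At time $t$, the width of the layer in the original variables is
\[
 \ell=R^{1+\nu},\qquad\text{so that}\quad R\ell/t^2=\ell^{-2}.
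\]
The next result gathers all that will be used in the sequel. Recall the notations \eqref{eq:DL}.

\begin{proposition}\label{prop:app}
There exist $t_0,K>0$ and real radial functions $A\ge0$ and $\phi$ in $\T$, with $(A,\phi)=(1,0)$ for $r\ge1$, such that:

\noindent $1.$ $\D A\in\F$ and $LA\in\F$.

\noindent $2.$ $|\nabla^2\phi|\lesssim1/t$ and $A^\si\lesssim R/t$.

\noindent $3.$ Outside the ball $\mathcal C_t=\{r\le R-K\ell\}$, we have $A\gtrsim1$. In $\mathcal C_t$, we have $V>0$ and
\[
 |\Delta^2\phi|+|DV|\lesssim V/t .
\]
$4.$ As $r\to0$, $r^{2\la-2}A^{2\si}-H_0(z)\to0$ uniformly in $z\in[0,1]$. As $t\to0$, $A^\si=o(R/t)$ uniformly for $r\le R$.
\end{proposition}

\subsection{Matching to all orders}

We first solve $E_1=E_2=0$ to infinite order in the region \eqref{eq:region}. The starting point is $\Phi=\Phi_0$, together with the function $a=a_\star$ defined by
\[
 H=\delta\,Y^{2\si}(Z)\,\frac{H_0(z)}{\kappa z}.
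\]
All the pairs considered below will satisfy
\begin{equation}\label{eq:structure}
 \Phi-\Phi_0,\ \d_z(\Phi-\Phi_0)\in\A^{1,1+\alpha},\qquad a-a_\star\in\A^{\alpha,1+\alpha}.
\end{equation}
For such a pair, $W\in\A^{0,0}$ and $\la sW-1\in\A^{1,0}$, so $M$ and $\tilde M$ preserve every space $\A^{j,k}$. Moreover, $H\in\A^{1,0}$ and $Xa\in\A^{-1,0}$, with inner terms $\delta Y^{2\si}$ and $\la\delta^{-1}Y'/Y$. The outer terms of $W$, $H$ and $Xa$ are $W_0$, $H_0$ and $Xa_0$. From \eqref{eq:incr}, we infer that for $j,k>0$,
\begin{equation}\label{eq:mapping}
 \psi,\d_z\psi\in\A^{j+1,k},\quad m\in\A^{j,k}\quad\Longrightarrow\quad I_1\in\A^{j+1,k},\quad I_2\in\A^{j,k}.
\end{equation}

\begin{lemma}\label{lem:induction}
For every $j\in\{\alpha,2\alpha,\dots\}$, there is a pair $(\Phi_j,a_j)$ satisfying \eqref{eq:structure}, whose errors are such that
\begin{equation}\label{eq:Hj}
 E_1\in\A^{j+1,j+1},\qquad E_2\in\A^{j,j+1}.
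\end{equation}
The difference $(\psi,m)$ between the pairs of indices $j+\alpha$ and $j$ satisfies $\psi,\d_z\psi\in\A^{j+1,j+1}$ and $m\in\A^{j,j+1}$. The first pair is $(\Phi_0+\delta^2\Psi_\star(Z),a_\star)$, where $\Psi_\star$ does not depend on $\log r$, and
\begin{equation}\label{eq:symbol}
 |\Psi_\star^{(n)}(Z)|\lesssim\langle Z\rangle^{2-n},\qquad Z\in\R,\quad n\in\N.
\end{equation}
\end{lemma}

\begin{proof}
\emph{First pair.} For $(\Phi_0,a_\star)$, Lemma~\ref{lem:Y} gives $H-H_0\in\A^{1,3}$, hence $E_1\in\A^{1,3}$. The inner term of $E_1$ vanishes by \eqref{eq:painleve}, so $E_1\in\A^{1+\alpha,3}$. For $z>0$, the Euler flow satisfies $E_2=0$, and
\[
 a_\star-a_0=\log\big(Y/(\kappa Z)^{\alpha/2}\big)=\O(Z^{-3})\quad\text{as }Z\to+\infty.
\]
Therefore $E_2\in\A^{0,3}$. Since $\theta Z=-\nu Z$, the inner term of $E_2$ has the form $g=c_1+c_2ZY'/Y$, for some constants $c_1,c_2$.

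Let $\Psi_\star$ be the solution of $L_2\Psi_\star=-g$ given by Lemma~\ref{lem:inner}. An integration by parts shows that $\Psi_\star'$ is a linear combination of $Z$ and $J$, hence \eqref{eq:symbol}. Take $\psi=\delta^2\Psi_\star\in\A^{2,1+\alpha}$ and $m=0$ in \eqref{eq:incr}. Then $I_1\in\A^{2,1+\alpha}$, and $I_2\in\A^{0,1+\alpha}$ has inner term $-g$. This yields \eqref{eq:Hj} for $j=\alpha$.

We now assume \eqref{eq:Hj} for some $j\ge\alpha$, and make three successive corrections.

\emph{Correction in the fluid.} The outer terms of $E_1$ and $E_2$ can be written $-\delta^{j+1}f_1$ and $-\delta^{j+1}f_2$, with $f_1$ and $f_2$ of orders $0$ and $-1$. We apply Lemma~\ref{lem:outer}, extend $\psi^\flat$ smoothly to $z<0$, and set
\[
 \psi=\delta^{j+1}\big(\chi(Z-3)\psi^\sharp+\psi^\flat\big),\qquad m=\delta^{j+1}\chi(Z-3)m^\sharp .
\]
The first part of $\psi$ is in $\A^{j+2,j+1}$. The second part is not truncated, so it belongs to $\A^{j+1,j+1}$ together with its $z$-derivative. Hence \eqref{eq:mapping} applies with $k=j+1$. The outer terms of $I_1$ and $I_2$ are the left hand sides of \eqref{eq:lineuler}, and they cancel those of $E_1$ and $E_2$. The new errors satisfy
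\[
 E_1\in\A^{j+1,j+1+\alpha},\qquad E_2\in\A^{j,j+1+\alpha}.
\]

\emph{Correction of the amplitude in the layer.} The inner term of $E_1$ is now $-\delta^{j+1}g_1$, with $g_1$ of order $-\alpha$. Take $\psi=0$ and $m=\delta^jN\in\A^{j,j+1+\alpha}$, where $L_1N=g_1$. Then \eqref{eq:mapping} applies with $k=j+1+\alpha$. Since $j>0$, the inner term of $I_1$ is $\delta^{j+1}L_1N$. We obtain $E_1\in\A^{j+1+\alpha,j+1+\alpha}$, and $E_2$ stays in $\A^{j,j+1+\alpha}$.

\emph{Correction of the phase in the layer.} The inner term of the resulting $E_2$ is $-\delta^jg_2$, with $g_2$ of order $-1-\alpha$. Take $m=0$ and $\psi=\delta^{j+2}\Psi\in\A^{j+2,j+1+\alpha}$, where $L_2\Psi=g_2$. Then $I_1\in\A^{j+2,j+1+\alpha}$, and $I_2\in\A^{j,j+1+\alpha}$ has inner term $\delta^jg_2$. This gives \eqref{eq:Hj} with $j+\alpha$ in place of $j$.
\end{proof}

Up to logarithms, the corrections and the errors of index $j$ are $\O(\delta^j)$ on the whole region \eqref{eq:region}, and each derivative costs a fixed power of $r$. We sum the corrections by Borel's method, multiplying the one of index $j$ by $\chi(-r/r_j)$, with $r_j\to0$ fast enough. We get a pair $(\Phi_\infty,a_\infty)$ for which $E_1$, $E_2$ and all their derivatives are $\O(r^\infty)$. Let $\phi_\infty=r^{2-\la}\Phi_\infty$.

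By \eqref{eq:symbol}, the functions $W$ and $XW$ are bounded for the first pair. The later corrections contribute elements of $\A^{\alpha,1+\alpha}$ to $W$, $XW$ and $a$, and these tend to zero with $r$. Consequently, on \eqref{eq:region},
\begin{equation}\label{eq:bulk}
 |\nabla^2\phi_\infty|\lesssim r^{-\la}\lesssim\frac1t,\qquad
 H=\delta\,Y^{2\si}(Z)\frac{H_0(z)}{\kappa z}\,e^{\O(\delta^{\alpha/2})} .
\end{equation}

\subsection{Choice of the phase in the cavity}

\begin{proof}[Proof of Proposition~\ref{prop:app}]
Let $\chi_1=\chi(Z/|\log r|)$. For $r\le r_0$, we set $A=\chi_1e^{a_\infty}$. We define $\phi$ by $\phi=\phi_\infty$ for $r\ge R$, and by
\[
 \d_r\phi=\frac r{\la t}+\tilde v,\qquad \tilde v=\chi_1\Big(\d_r\phi_\infty-\frac r{\la t}\Big),\qquad\text{for }r\le R.
\]
Near the center, $\phi$ is the sum of $r^2/(2\la t)$ and a function of time, so it is smooth. Finally, with $\chi_2=\chi(-2r/r_0)$, we replace $(A,\phi)$ by $(\chi_2A+1-\chi_2,\chi_2\phi)$. We take $t_0$ so small that $R<r_0/2$. By construction, $A,\phi\in\T$.

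Where $\chi_1\neq1$, we have $Y(Z)\lesssim\exp(-c|\log r|^{3/2})$. In that region, $A$ and its derivatives are therefore $\O(t^\infty)$. Where $\chi_1=\chi_2=1$, the errors $E_1$ and $E_2$ are $\O(r^\infty)$. The region $\chi_2\ne1$ is away from the origin. This proves the first point.

The fourth point and the upper bound for $A$ follow from \eqref{eq:bulk}, since $Y^{2\si}-\kappa Z_+$ is bounded. For any fixed $K$, \eqref{eq:bulk} also gives $A^{2\si}\gtrsim\delta r^{2-2\la}\gtrsim1$ for $R-K\ell\le r\le r_0/2$. Hence $A\gtrsim1$ outside $\mathcal C_t$.

It remains to study the region $r\le R$. Let $D_0=\d_t+\frac r{\la t}\d_r$, so that $\la tD_0=\theta$. The function $\tilde v$ is supported in $R-r\lesssim\ell|\log t|$. On its support,
\[
 \d_r\phi_\infty-\frac r{\la t}=r^{1-\la}\delta\big(cZ+\la\Psi_\star'(Z)+\O(\delta^{\alpha/2})\big)
\]
for some constant $c$, and the bound on the remainder is stable under $\theta$ and $\delta\d_z$. In view of \eqref{eq:symbol}, we infer that for all $l,n\in\N$,
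\begin{equation}\label{eq:vtilde}
 |(tD_0)^l\d_r^n\tilde v|\lesssim t^{-1}(R-r+\ell)^{1-n}.
\end{equation}
In particular, $|\nabla^2\phi|\lesssim1/t$, which completes the proof of the second point, and $|\Delta^2\phi|\lesssim t^{-1}\ell^{-2}$.

Let $U=\d_t\phi+\frac12|\nabla\phi|^2$. We have $\d_rU=D_0\d_r\phi+\tilde v\,\d_r^2\phi$. By \eqref{eq:vtilde}, uniformly for $r\le R$ as $t\to0$,
\[
 \d_rU=-\frac r{t^2}\Big(\frac{\la-1}{\la^2}+o(1)\Big),\qquad |\d_rD_0U|\lesssim\frac R{t^3}.
\]
By \eqref{eq:E} and \eqref{eq:painleve}, the inner term of $r^{2\la-2}U=-\d_z\Phi+\frac12W^2$ is $-\kappa\delta Z$. Hence
\[
 |U|+|tD_0U|\lesssim R^{2-2\la+\nu}=\ell^{-2}\qquad\text{at }r=R .
\]
We integrate from $r=R$ towards the center, and recall that $R\ell/t^2=\ell^{-2}$. If $K$ is large, we obtain, in $\mathcal C_t$,
\[
 U\gtrsim\frac{R(R-r)}{t^2}\gtrsim\ell^{-2},\qquad
 |DU|\le|D_0U|+|\tilde v\,\d_rU|\lesssim\frac{R(R-r)}{t^3}\lesssim\frac Ut .
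\]
Finally, $V=U+A^{2\si}$, and
\begin{equation}\label{eq:DA}
 D(A^{2\si})=-\si A^{2\si}\Delta\phi+2\si A^{2\si-1}\D A=\O\big(A^{2\si}/t+1\big).
\end{equation}
The third point follows.
\end{proof}

\subsection{Removing the error at $t=0$}

So far, the error is small near the origin only. Write $f(u)=|u|^{2\si}u$ and $\mathcal R(u)=i\d_tu+\frac12\Delta u-f(u)$.

\begin{corollary}\label{cor:app}
There exists $u_{\rm app}\in\T$, radial and supported in $\{r\le2\}$, such that $u_{\rm app}-Ae^{i\phi}\in\F$, and such that $\mathcal R(u_{\rm app})$ and all its derivatives are $\O(t^\infty)$, uniformly in $x$.
\end{corollary}

\begin{proof}
Let $u_0=\chi(-r)Ae^{i\phi}$. By \eqref{eq:madelung}, $\mathcal R(u_0)\in\F$. Suppose that $u_n\in\T$ and $\mathcal R(u_n)=t^ne_n$, with $e_n\in\F$, and set
\[
 u_{n+1}=u_n+\frac{i\,t^{n+1}}{n+1}\,e_n(0,x).
\]
We have $e_n(0,\cdot)\in\F$ and $e_n-e_n(0,\cdot)\in t\F$. Since $f$ is a polynomial and $\F$ is an ideal of $\T$, we infer $\mathcal R(u_{n+1})\in t^{n+1}\F$. All the corrections are radial, supported in $\{r\le2\}$, and flat at $x=0$. We sum them by Borel's method in the variable $t$.
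\end{proof}

\section{Estimating the linearized flow}\label{sec:flow}

Denote by $\U(t,\tau)$ the real-linear propagator of the equation
\begin{equation}\label{eq:lin}
 i\d_tq+\frac12\Delta q=f'(u_{\rm app})q,\qquad 0<t\le t_0 .
\end{equation}
For positive times the coefficients are smooth, with bounded derivatives, so $\U(t,\tau)$ preserves $\Sch(\R^d)$. For $k\in\N$, let $\Sigma^k$ be the space defined by the norm
\[
 \|q\|_k=\sum_{|\beta|+|\gamma|\le k}\|x^\beta\d^\gamma q\|_{H^1}.
\]

\begin{proposition}\label{prop:flow}
If $t_0$ is small enough, then for every $k$ there exists $C_k$ such that
\[
 \|\U(t,\tau)q\|_k\le C_k\tau^{-C_k}\|q\|_k,\qquad 0<\tau\le t\le t_0 .
\]
\end{proposition}

The proof uses the energy of the linearized amplitude equation, as in the work of Chiron and Rousset \cite{CR09}. Estimating its time derivative term by term would lose a negative power of $\eps$ in the layer. To avoid this, we factor out the amplitude, in the spirit of \cite{LM99}, after adding a small constant to it.

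\begin{proof}
\emph{Step 1: the amplitude equation.} Let $q$ be a Schwartz solution of \eqref{eq:lin}, and let $b=e^{-i\phi}q$ be the corresponding complex perturbation of the amplitude. Since $u_{\rm app}-Ae^{i\phi}\in\F$, we have
\begin{equation}\label{eq:b}
 \D b=-i\L b+g,\qquad \L b=Lb+2\si A^{2\si}\RE b,\qquad g=e_1b+e_2\overline b,
\end{equation}
with $e_1,e_2\in\F$. We use the real scalar product $(b_1,b_2)=\RE\int b_1\overline{b_2}$. The operator $\L$ is symmetric, and $\D-\d_t$ is skew-symmetric. A direct computation gives
\[
 [\D,L]=\DIV\big(\nabla^2\phi\,\nabla\,\cdot\,\big)+V_1,\qquad V_1=\frac14\Delta^2\phi+DV .
\]
The key remark is that $A$ is almost annihilated by this commutator, as well as by $L$:
\[
 LA\in\F,\qquad [\D,L]A=\D(LA)-L(\D A)\in\F .
\]

\emph{Step 2: factorization.} Fix $n$ such that $t^nV$ and $t^nV_1$ are bounded, and set $B=A+t^n>0$. For a real symmetric matrix field $Q$, an integration by parts at fixed time yields
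\[
 \big(-\DIV(Q\nabla b),b\big)=\int B^2\,Q\nabla\frac bB\cdot\nabla\frac{\overline b}B-\int\frac{\DIV(Q\nabla B)}B|b|^2 .
\]
Taking $Q=\frac12\mathrm{Id}$, and then $Q=\nabla^2\phi$, we get
\begin{align*}
 (Lb,b)&=\frac12\int B^2\Big|\nabla\frac bB\Big|^2+\int\frac{LA+t^nV}B|b|^2,\\
 ([\D,L]b,b)&=-\int B^2\,\nabla^2\phi\,\nabla\frac bB\cdot\nabla\frac{\overline b}B+\int\frac{[\D,L]A+t^nV_1}B|b|^2 .
\end{align*}
Outside $\mathcal C_t$ we have $B\gtrsim1$, so both quotients in front of $|b|^2$ are bounded. In $\mathcal C_t$, the elements of $\F$ are $\O(t^\infty)$, so $LA/B$ and $[\D,L]A/B$ are bounded there too. Consider the nonnegative quantity
\[
 \mathcal P(b)=\frac12\int B^2\Big|\nabla\frac bB\Big|^2+\int_{\mathcal C_t}\frac{t^nV}B|b|^2+2\si\int A^{2\si}(\RE b)^2 .
\]
We have $|\nabla^2\phi|\lesssim1/t$ everywhere, and $|V_1|\lesssim V/t$ in $\mathcal C_t$. Together with \eqref{eq:DA}, this gives
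\begin{equation}\label{eq:forms}
 \big|(\L b,b)-\mathcal P(b)\big|\lesssim\|b\|_{L^2}^2,\qquad
 \big|([\D,\L]b,b)\big|\lesssim\frac1t\mathcal P(b)+\|b\|_{L^2}^2 .
\end{equation}

\emph{Step 3: energy estimate.} Let
\[
 \E(b)=(\L b,b)+R^{-2}\|b\|_{L^2}^2 .
\]
For $t_0$ small, \eqref{eq:forms} shows that $\E(b)$ is equivalent to $\mathcal P(b)+R^{-2}\|b\|_{L^2}^2$, uniformly in $t$. We differentiate $\E(b)$ by using \eqref{eq:b}. We have $(\L b,i\L b)=0$ and $(b,iLb)=0$, and $R$ is increasing. The Cauchy--Schwarz inequality for the positive form $\E$ then yields
\[
 \frac d{dt}\E(b)\le([\D,\L]b,b)+\frac{4\si}{R^2}\int A^{2\si}|\RE b|\,|b|+2\sqrt{\E(b)\E(g)} .
\]
The first term is $\O(\E(b)/t)$, by \eqref{eq:forms}. Since $A^\si\lesssim R/t$, the second one is bounded by
\[
 \frac Ct\,\|A^\si\RE b\|_{L^2}\,\frac{\|b\|_{L^2}}R\lesssim\frac{\E(b)}t .
\]
The functions $e_l$, $\nabla e_l$ and $A^\si e_l$ belong to $\F$, so they are bounded. Hence $\mathcal P(g)\lesssim\mathcal P(b)+\|b\|_{L^2}^2$, and $\E(g)\lesssim\E(b)$. Altogether,
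\[
 \frac d{dt}\E(b)\le\frac Ct\,\E(b),\qquad\text{so}\qquad \E(b(t))\le(t/\tau)^C\,\E(b(\tau)).
\]
The functions $V$, $A$ and $\nabla\phi$ are $\O(t^{-C})$. Therefore, for a larger $C$,
\[
 t^C\|q\|_{H^1}^2\lesssim\E(b)\lesssim t^{-C}\|q\|_{H^1}^2 .
\]
This proves the proposition for $k=0$.

\emph{Step 4: higher norms.} The function $x^\beta\d^\gamma q$ solves \eqref{eq:lin} with a source term. This term is a linear combination, with coefficients in $\T$, of functions $x^{\beta'}\d^{\gamma'}q$ and their conjugates. Here $|\beta'|+|\gamma'|\le|\beta|+|\gamma|$, and $(|\beta'|,|\gamma'|)$ strictly precedes $(|\beta|,|\gamma|)$ in the lexicographic order. We conclude by Duhamel's formula and a finite induction, each step of which costs a power of $\tau$.
\end{proof}

\section{End of the proof of Theorem~\ref{theo:main}}\label{sec:end}

\subsection{Construction of the exact solution}

We seek a solution to \eqref{eq:nls} of the form $u_{\rm app}+q$, by solving
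\begin{equation}\label{eq:duhamel}
 q(t)=\int_0^t\U(t,\tau)\Big[i\mathcal R(u_{\rm app})(\tau)-i\mathcal N(q)(\tau)\Big]d\tau ,
\end{equation}
where $\mathcal N(q)=f(u_{\rm app}+q)-f(u_{\rm app})-f'(u_{\rm app})q$.

Let $k\ge d$, so that $\Sigma^k$ is an algebra embedded in $L^\infty$. The function $\mathcal N(q)$ is a polynomial in $(q,\overline q)$ with coefficients in $\T$, and its terms have degree at least two. Thus, for $\|q\|_k,\|\tilde q\|_k\le1$,
\[
 \|\mathcal N(q)-\mathcal N(\tilde q)\|_k\le C_k't^{-C_k'}\big(\|q\|_k+\|\tilde q\|_k\big)\|q-\tilde q\|_k .
\]
By Corollary~\ref{cor:app}, $\|\mathcal R(u_{\rm app})(t)\|_k=\O(t^\infty)$. Let $n>C_k+C_k'$, and consider the set
\[
 \Big\{q\in C((0,T];\Sigma^k)\ \text{radial},\quad \sup_{0<t\le T}t^{-n}\|q(t)\|_k\le1\Big\}.
\]
By Proposition~\ref{prop:flow}, the right hand side of \eqref{eq:duhamel} maps this set into itself and is a contraction, provided that $T=T(k,n)$ is small.

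Fix one such pair $(k,n)$, with the corresponding time $T$ and fixed point $q$. By uniqueness, the fixed points obtained for larger $k$ and $n$ coincide with $q$ near $t=0$. Hence $q(t)=\O(t^\infty)$ in every space $\Sigma^k$. The solution $u_{\rm app}+q$ is bounded on compact subintervals of $(0,T]$, so regularity and spatial decay propagate up to time $T$. Therefore $u_{\rm app}+q\in C^\infty((0,T];\Sch(\R^d))$.

We finally reverse time. The function
\[
 u(t,x)=\overline{(u_{\rm app}+q)}(T-t,x),\qquad 0\le t<T,
\]
is a radial solution to \eqref{eq:nls}, with $u(0)\in\Sch(\R^d)$. We have $u_{\rm app}+q-Ae^{i\phi}\in\F$. Since $(R/t)^2=t^{2/\la-2}$, the second and fourth points of Proposition~\ref{prop:app} give the first two assertions of the theorem. The third assertion holds because functions in $\T$ extend smoothly to $t=0$ away from the origin, and because $H_0(1)>0$.

This proves the theorem under Assumption~\ref{hyp:profile}. By Proposition~\ref{prop:profile}, it holds for all sufficiently large integers $\si$.

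\subsection{Proof of Corollary~\ref{cor:torus}}

The functions $A$ and $\phi$ are constant for $r\ge1$, and $u_{\rm app}$ vanishes for $r\ge2$. They can thus be viewed as smooth functions on the torus with fundamental domain $[-\pi,\pi]^d$. The proof of Proposition~\ref{prop:flow} uses only integrations by parts and pointwise bounds, and it does not require the perturbation to be radial. It remains valid on the torus, with $H^{k+1}$ in place of $\Sigma^k$. So does the fixed point argument, without the restriction to radial functions.

\begin{thebibliography}{99}

\bibitem{Bo00} J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

\bibitem{BK63} K.~V. Brushlinskii and Ya.~M. Kazhdan, \emph{On auto-models in the solution of certain problems of gas dynamics}, Russian Math. Surveys \textbf{18} (1963), no.~2, 1--22.

\bibitem{CGSS} G.~Cao-Labora, J.~G\'omez-Serrano, J.~Shi and G.~Staffilani, \emph{Non-radial implosion for the defocusing nonlinear Schr\"odinger equation in $\mathbb T^d$ and $\mathbb R^d$}, preprint, 2024.

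\bibitem{Ca13} R.~Carles, \emph{On Fourier time-splitting methods for nonlinear Schr\"odinger equations in the semiclassical limit}, SIAM J. Numer. Anal. \textbf{51} (2013), 3232--3258; arXiv:1209.3903.

\bibitem{CR09} D.~Chiron and F.~Rousset, \emph{Geometric optics and boundary layers for nonlinear Schr\"odinger equations}, Comm. Math. Phys. \textbf{288} (2009), 503--546.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\mathbb R^3$}, Ann. of Math. \textbf{167} (2008), 767--865.

\bibitem{DPS} F.~Dalfovo, L.~Pitaevskii and S.~Stringari, \emph{Order parameter at the boundary of a trapped Bose gas}, Phys. Rev. A \textbf{54} (1996), 4213--4217.

\bibitem{GP11} C.~Gallo and D.~Pelinovsky, \emph{On the Thomas--Fermi ground state in a harmonic potential}, Asymptot. Anal. \textbf{73} (2011), 53--96.

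\bibitem{Gr98} E.~Grenier, \emph{Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc. \textbf{126} (1998), 523--530.

\bibitem{Gri01} D.~Grieser, \emph{Basics of the $b$-calculus}, in: Approaches to Singular Analysis, Oper. Theory Adv. Appl. \textbf{125}, Birkh\"auser, 2001, 30--84.

\bibitem{HM80} S.~P. Hastings and J.~B. McLeod, \emph{A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation}, Arch. Rational Mech. Anal. \textbf{73} (1980), 31--51.

\bibitem{Hu60} C.~Hunter, \emph{On the collapse of an empty cavity in water}, J. Fluid Mech. \textbf{8} (1960), 241--263.

\bibitem{LM99} L.~Lassoued and P.~Mironescu, \emph{Ginzburg--Landau type energy with discontinuous constraint}, J. Anal. Math. \textbf{77} (1999), 1--26.

\bibitem{La81} R.~B. Lazarus, \emph{Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. \textbf{18} (1981), 316--371.

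\bibitem{Me90} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022), 247--413.

\bibitem{MRRS2} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On the implosion of a compressible fluid I: smooth self-similar inviscid profiles}, Ann. of Math. \textbf{196} (2022), 567--778.

\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Ra17} Lord Rayleigh, \emph{On the pressure developed in a liquid during the collapse of a spherical cavity}, Philos. Mag. \textbf{34} (1917), 94--98.

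\bibitem{SWZ} F.~Shao, D.~Wei and Z.~Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, Forum Math. Pi \textbf{13} (2025).

\bibitem{Ta18} T.~Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE \textbf{11} (2018), 383--438.

\end{thebibliography}

\end{document}
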